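\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,text={145mm,240mm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section} \numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\dR}{{\rm dR}}
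\newcommand{\ch}{{\rm ch}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Num}{{\rm N}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Def}{{\bf (Def)}}
\newcommand{\VH}{{\bf (VH)}}
\newcommand{\Lef}{{\bf (B)}}

\begin{document}

\title[Deformation and the standard conjectures]{The variational Hodge conjecture implies the numerical standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Grothendieck's variational Hodge conjecture implies the standard conjectures modulo numerical equivalence for all smooth projective complex varieties. In particular it implies that numerical motives form a graded Tannakian category. It suffices to assume that cycle classes which remain Hodge can be deformed to first order. The same hypothesis gives the Lefschetz standard conjecture in Betti cohomology for every variety $X$ such that no ${\rm Hom}(H^i(X),H^{i+1}(X))$ contains a Hodge structure of rank two or four.
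\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $X$ be a smooth projective complex variety of dimension $n$ with hyperplane class $L$. For $0\le i\le n$ let $\theta_i$ be the endomorphism of $H^*(X,\Q)$ which inverts $L^{n-i}:H^i\to H^{2n-i}$ and vanishes in degrees other than $2n-i$. In characteristic $0$ all of Grothendieck's standard conjectures follow from the one of Lefschetz type \cite{Kl}.

\medskip

$\Lef_X$: Every $\theta_i$ is induced by an algebraic correspondence.

\medskip

We compare it with the variational Hodge conjecture \cite[p.~103]{Gr}, in the form given in \cite[Conj.~A.1]{BEK}.

\medskip

$\VH$: Let $\sW\to U$ be a smooth projective morphism onto a smooth variety in characteristic $0$, let $u\in U$ and let $\xi_u\in K_0(\sW_u)_\Q$. If $\ch(\xi_u)$ extends to $H^*_\dR(\sW)$, then $\ch(\xi_u)=\ch(\xi|_{\sW_u})$ for some $\xi\in K_0(\sW)_\Q$.

\medskip

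Bloch, Esnault and Kerz divide $\VH$ into a deformation problem and an algebraization problem. We only need the first step of the former. Let $k$ be a field of characteristic $0$, let $\sW$ be smooth and projective over $k[[t]]$, and write $\sW_m$ for its reduction modulo $t^m$. We say that $\xi_1\in K_0(\sW_1)_\Q$ \emph{remains Hodge} if the horizontal extension of $\ch(\xi_1)$ lies in $\bigoplus_p F^pH^{2p}_\dR(\sW/k[[t]])$.

\medskip

$\Def$: For all $k$ and $\sW$, if $\xi_1$ remains Hodge, then there is $\xi_2\in K_0(\sW_2)_\Q$ with $\ch(\xi_2|_{\sW_1})=\ch(\xi_1)$ in $H^*_\dR(\sW_1/k)$.

\medskip

By Andr\'e \cite{An} and by \cite[Prop.~A.2]{BEK} one has
\[
\Lef_X \text{ for all } X\quad\Longrightarrow\quad \VH\quad\Longrightarrow\quad\Def .
\]
The conclusion of $\Def$ is known, even to all orders, if the generic fiber of $\sW$ has Chow--K\"unneth projectors in even degrees \cite[Thm.~1.2]{BEK}. It is also known if $k$ is algebraic over $\Q$, see \cite{BEK}, \cite{GG}, \cite{Mor}. So one might expect $\Def$ to be much weaker than the standard conjectures. Our main theorem says that it already contains their numerical form. We write $\Num^p(X)$ for the space of rational cycles of codimension $p$ modulo numerical equivalence.

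\begin{thm}\label{main}
Assume $\Def$, which holds under $\VH$. Then the following statements are true for all smooth projective complex varieties $X$.
\begin{itemize}
\item[(i)] For $2p\le n$ the map $L^{n-2p}:\Num^p(X)\to\Num^{n-p}(X)$ is bijective.
\item[(ii)] For $2p\le n$ the form $(-1)^p\deg(L^{n-2p}xy)$ is positive definite on the kernel of $L^{n-2p+1}$ in $\Num^p(X)$.
\item[(iii)] The diagonal is a sum of orthogonal idempotents $\pi_0,\dots,\pi_{2n}$ in $\Num^n(X\times X)$. They are independent of $L$, commute with all correspondences of degree $0$ between varieties and satisfy the K\"unneth formula. For $i\le n$ there is $\theta_i\in\Num^i(X\times X)$ with $\theta_iL^{n-i}=\pi_i$ and $L^{n-i}\theta_i=\pi_{2n-i}$.
\end{itemize}
Moreover, after the usual change of signs by means of the $\pi_i$, numerical motives over $\CC$ form a semisimple graded Tannakian category.
\end{thm}

No hypothesis on K\"unneth components is made. For homological equivalence we find a single possible obstruction, and we bound its size independently of $X$.

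\begin{thm}\label{main2}
Assume $\Def$. If $\Lef_X$ fails, then
\begin{itemize}
\item[(i)] $H^*(X,\Q)$ has a non-zero endomorphism of degree $1$ which commutes with all algebraic correspondences, and
\item[(ii)] for some $i$ the Hodge structure ${\rm Hom}(H^i(X,\Q),H^{i+1}(X,\Q))$ has a sub-Hodge structure of rank $2$ or $4$. Under $\VH$ it has one of rank~$2$.
\end{itemize}
\end{thm}

\begin{rmk}
Both theorems are implications between conjectures, and we prove neither $\VH$ nor $\Lef_X$ unconditionally. We also do not know how to exclude the rank $2$ case of Theorem~\ref{main2}. This case is all that separates our results from the equivalence of $\VH$ with the standard conjectures.
\end{rmk}

The hypothesis is used only once. Let $\iota:Y\to X$ be a smooth hyperplane section. The conjecture $\Lef_X$ predicts that $\iota_*$ is divisible by $L$ as an algebraic correspondence. In Section~\ref{ci} we deduce from $\Def$ that $\iota_*^{\otimes r}$ is a sum of correspondences, each divisible by $L$ in all but two of the $r$ factors. This rests on an obstruction computed in Section~\ref{sextic}.

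The rest of the proof exploits the fact that the number two does not depend on $r$. In Section~\ref{der} we show that a natural derivation of cohomology of positive degree must have degree $1$ and obeys the K\"ahler identities. Its cohomology is a smaller cohomology theory, which still satisfies the Hodge--Riemann relations. After finitely many steps no such derivation is left. Then the $\theta_i$ are fractions of algebraic classes (Section~\ref{frac}), and the denominators can be cancelled (Section~\ref{inv}).

To our knowledge no converse of Andr\'e's theorem has appeared in the literature. Beilinson \cite{Be} deduced the standard conjectures from the existence of a motivic $t$-structure, and from a conjecture of Suslin. Jannsen \cite{Ja} proved that numerical motives are semisimple, and that they are Tannakian if the K\"unneth projectors are algebraic. Several of our tools are borrowed. The obstruction in Section~\ref{sextic} is of the type studied by Green and Griffiths \cite{GG}, and we detect it with the twisted vector fields of Clemens, Ein and Voisin, see \cite{Vo}. Taking the cohomology of an odd derivation is the construction of Duflo and Serganova \cite{DS}. The fractions in Section~\ref{frac} are those of O'Sullivan's super Tannakian hull \cite{OS}, for which we give a short direct argument in our setting.

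From now on a \emph{variety} is a smooth projective equidimensional scheme over $\CC$, not necessarily connected.

\section{A line on a sextic threefold}\label{sextic}

\noindent
Let $\ell\subset\PP^4$ be the line $x_1=x_2=x_3=0$. Put $G=\sum_I b_Ix^I$, where $x^I$ runs through the monomials of degree $6$ vanishing on $\ell$. Let $k$ be a field of rational functions over $\CC$ in finitely many variables, among which are the $b_I$. The sextic $R\subset\PP^4_k$ defined by $G$ is smooth. Away from $\ell$ this is Bertini's theorem, and on $\ell$ the three generic binary forms $\partial G/\partial x_i|_\ell$, $i=1,2,3$, have no common zero. We have $K_R=\sO(1)$, and the normal bundle $\sN$ of $\ell$ in $R$ sits in an exact sequence
\begin{equation}\label{normal}
0\to\sN\to\sO_\ell(1)^{\oplus3}\xrightarrow{(\partial G/\partial x_i)}\sO_\ell(6)\to0 .
\end{equation}
So $\chi(\sN)=-1$, and $H^0(\sO_\ell(6))$ surjects onto $H^1(\sN)\ne0$. Fix a sextic form $G_1$ with non-zero image in $H^1(\sN)$. Let $R_2$ be the hypersurface $G+tG_1=0$ over $k[t]/(t^2)$.

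Let $\Theta$ be the dual of the locally free sheaf $\Omega^1_{R/\CC}$. Applying a derivation to the ideal of $\ell$ defines a map $\Theta\to\sN$.

\begin{lem}\label{fields}
The map $H^0(R,\Theta(1))\to H^0(\ell,\sN(1))$ is surjective.
\end{lem}

\begin{proof}
By \eqref{normal} a section of $\sN(1)$ is a triple of quadratic forms $q_i(x_0,x_4)$ such that $\sum_{i=1}^3q_i\,\partial G/\partial x_i$ vanishes on $\ell$. We can write this sum as $\sum_Il_Ix^I$ with linear forms $l_I$. The $\CC$-derivation
\[
\sum_{i=1}^3q_i\frac{\partial}{\partial x_i}-\sum_Il_I\frac{\partial}{\partial b_I}
\]
of $k[x_0,\dots,x_4]$ has degree $1$ and kills $G$. It defines a section of $\Theta(1)$ with image $(q_1,q_2,q_3)$.
\end{proof}

\begin{prop}\label{obstr}
Let $M$ be a variety and let $u\in K_0(M_k)_\Q$. If $u\boxtimes[\sO_\ell]$ lifts from $K_0(M\times_\CC R)_\Q$ to $K_0(M\times_\CC R_2)_\Q$, then $\ch(u)=0$ in $H^*_\dR(M_k/k)$.
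\end{prop}

\begin{proof}
As $k/\CC$ is purely transcendental, $u$ comes from $K_0(M)_\Q$. Suppose that $\ch(u)\ne0$. Apply the Chern character with values in $\bigoplus_pH^p(\Omega^p_{-/\CC})$ and the K\"unneth formula for $M\times_\CC R_2$. It follows that the class $\cl(\ell)\in H^2(R,\Omega^2_{R/\CC})$ lifts to $H^2(R_2,\Omega^2_{R_2/\CC})$.

Let $\kappa\in H^1(R,\Theta)$ be the class of the extension
\[
0\to\sO_R\,dt\to\Omega^1_{R_2/\CC}|_R\to\Omega^1_{R/\CC}\to0 .
\]
Taking second exterior powers, we see that the contraction of $\cl(\ell)$ with $\kappa$ vanishes in $H^3(R,\Omega^1_{R/\CC})$. Hence
\begin{equation}\label{pairing}
\langle\cl(\ell),\kappa\wedge v\rangle=0\quad\text{in } H^3(R,K_R)=k
\end{equation}
for all $v\in H^0(R,\Theta\otimes K_R)$.

The linear form on $H^1(R,\bigwedge^2\Theta\otimes K_R)$ which is Serre dual to $\cl(\ell)$ is the restriction to $H^1(\ell,\bigwedge^2\sN\otimes K_R)=H^1(\ell,K_\ell)$. So up to sign \eqref{pairing} is the Serre pairing on $\ell$ of the images $\bar\kappa\in H^1(\sN)$ and $\bar v\in H^0(\sN(1))$. Now $\kappa$ is the image of the Kodaira--Spencer class, so $\pm\bar\kappa$ is the image of $G_1$ and is non-zero. By Lemma~\ref{fields} the section $\bar v$ is arbitrary. This is a contradiction.
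\end{proof}

\section{Complete intersections}\label{ci}

\noindent
In the rest of the paper we assume either $\VH$, and then put $c=1$, or $\Def$, and then put $c=2$. Let $X$ be an embedded variety of positive dimension and let $\iota:Y\to X$ be a smooth hyperplane section. We write $L_j$ for the pullback of $L$ from the $j$-th factor of $X^r$.

\begin{thm}\label{defect}
For every $r\ge1$ there are algebraic correspondences
\[
\Gamma_J:H^*(Y^r,\Q)\to H^{*+2|J|}(X^r,\Q),\qquad J\subset\{1,\dots,r\},\quad|J|\le c,
\]
such that
\begin{equation}\label{key}
\iota_*^{\otimes r}=\sum_{|J|\le c}\Big(\prod_{j\notin J}L_j\Big)\circ\Gamma_J .
\end{equation}
\end{thm}

We first construct the family to which the hypothesis will be applied. Let $\Pi$ be the dual projective space and let $\sY\subset X\times\Pi$ be the universal hyperplane section. Consider
\[
f:\sX=\sY^r\longrightarrow S=\Pi^r,\qquad e=\dim S .
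\]
Let $o\in S$ be the point given by $Y$ in every factor. The map $f$ is smooth over a neighborhood of $o$, and $F=f^{-1}(o)=Y^r$. Since $\sY$ is a projective bundle over $X$, the variety $\sX$ is smooth, and $K_0(X^r\times S\times M)\to K_0(\sX\times M)$ is surjective for every variety $M$. If $s_j$ is the hyperplane class of the $j$-th factor of $S$, then $\sX$ has class $\prod_j(L_j+s_j)$ in $X^r\times S$.

We treat two cases together. In each of them $\sO(1)$ is the Segre bundle on $S\times\PP$ and $\eta$ is its class.
\begin{itemize}
\item[(a)] $\PP=\PP^1$, $Z\subset\PP$ is a point, $\sE=\sO(1)^{\oplus e}$ and $m=1$.
\item[(b)] $\PP=\PP^4$, $Z=\ell$, $\sE=\sO(1)^{\oplus e}\oplus\sO_{\PP^4}(6)$ and $m=3$.
\end{itemize}
Put $V=H^0(S\times\PP,\sE)$ and let $V_0\subset V$ consist of the sections vanishing on $\{o\}\times Z$. For $\sigma\in V$ let $T_\sigma\subset S\times\PP$ be its zero scheme and let $W_\sigma\subset\sX\times\PP$ be the preimage of $T_\sigma$. Let $R_\sigma$ be $\PP^1$ in case (a), and the sextic given by the last component of $\sigma$ in case (b). Let $U\subset V$ be the open set on which $R_\sigma$ and $W_\sigma$ are smooth of the expected dimension. For $\sigma\in V_0$ we have $F\times Z\subset W_\sigma$, which gives a cycle $\Delta_F\times Z$ on $F\times W_\sigma$.

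\begin{lem}\label{flat}
The set $U\cap V_0$ is not empty. The local system on $U$ with fibers $H^*(F\times W_\sigma,\Q)$ has a global section whose value at every $\sigma\in U\cap V_0$ is the class of $\Delta_F\times Z$.
\end{lem}

\begin{proof}
Let $\sigma\in V_0$ be general. We have seen that $R_\sigma$ is smooth. The ideal of $\{o\}\times Z$ in $S\times R_\sigma$ is generated by sections of $\sO(1)$. By Bertini's theorem on $\sX\times R_\sigma$, the scheme $W_\sigma$ is smooth away from $F\times Z$. The twisted conormal bundle of $\{o\}\times Z$ is globally generated of rank $e+\dim Z+1$, so $e$ general sections of it are everywhere independent. Thus $T_\sigma$ is smooth along $\{o\}\times Z$, and $W_\sigma$ is smooth along $F\times Z$.

For the second assertion we show that the restriction maps
\begin{equation}\label{restr}
H^*(W_\sigma,\Q)\to H^*(F\times Z,\Q),\qquad\sigma\in U\cap V_0,
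\end{equation}
extend to a morphism of local systems on $U$ with constant target. This suffices by Poincar\'e duality.

By the decomposition theorem \cite[6.2.5]{BBD}, $Rf_*\Q$ is a direct sum of shifts of complexes $K$ such that $K[e]$ is perverse. Near $o$ each $K$ is a local system in degree $0$, possibly zero. We also write $K$ for its pullbacks. By proper base change the local system $H^*(W_\sigma,\Q)$ is a direct sum of local systems $H^j(T_\sigma,K)$. The map \eqref{restr} is the sum of the restriction maps $H^j(T_\sigma,K)\to H^j(Z,K_o)$. These vanish for $j\ge m$, because $m>2\dim Z$.

Let $j<m$. The complement of $T_\sigma$ in $S\times R_\sigma$ is a union of $e$ affine open sets, and $K[e+m]$ is perverse on it. By Artin vanishing its cohomology with compact support and coefficients in $K$ is zero in degrees $\le m$. Together with the K\"unneth formula and the Lefschetz theorem for $R_\sigma\subset\PP$ this gives
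\[
H^j(S\times\PP,K)\xrightarrow{\sim}H^j(S\times R_\sigma,K)\xrightarrow{\sim}H^j(T_\sigma,K)
\]
for all $\sigma\in U$. So these summands are constant. On them \eqref{restr} is the restriction from $S\times\PP$ to $\{o\}\times Z$, which does not depend on $\sigma$.
\end{proof}

By the theorem of the fixed part \cite[4.1]{De1}, the section of Lemma~\ref{flat} comes from the cohomology of the total space and is a Hodge class at every point of $U$. In particular it is an algebraic horizontal section of $F^pH^{2p}_\dR$, where $p$ is the codimension of $\Delta_F\times Z$.

\begin{proof}[Proof of Theorem~\ref{defect}]
Put $M=F\times X^r$ and let $\Gamma\subset M$ be the graph of the inclusion $F\to X^r$. It induces $\iota_*^{\otimes r}$. Let $\pr:M\times S\times\PP\to M$ be the projection.

\smallskip

Assume $\VH$ and take case (a). The total space of the family $(F\times W_\sigma)_{\sigma\in U}$ is open in a vector bundle over $F\times\sX\times\PP$. So its $K_0$ is a quotient of $K_0(M\times S\times\PP)$. Fix $\sigma\in U\cap V_0$. By $\VH$ the class of $\Delta_F\times Z$ on $F\times W_\sigma$ is the restriction of an algebraic class $\alpha$ on $M\times S\times\PP$. Pushing forward to $M$ gives
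\[
[\Gamma]=\pr_*\Big(\alpha\cdot\eta^e\cdot\prod_j(L_j+s_j)\Big).
\]
Since $S\times\PP$ has dimension $e+1$, the terms with more than one factor $s_j$ vanish. This is \eqref{key} with $c=1$.

\smallskip

Now assume $\Def$ and take case (b). Let $k=\CC(V_0)$ and let $\sigma\in V_0(k)$ be the generic point. Then $R_\sigma$ is the sextic $R$ of Section~\ref{sextic}. Let $\sW$ be the pullback of our family along the $k[[t]]$-point $\sigma+t(0,G_1)$ of $U$, so that $\sW_1=F\times W_\sigma$. Choose $\xi_1$ with $\ch(\xi_1)=[\Delta_F\times\ell]$. By Lemma~\ref{flat} it remains Hodge. Thus there is $\xi\in K_0(\sW_1)_\Q$ which lifts to $\sW_2$ and satisfies $\ch(\xi)=[\Delta_F\times\ell]$.

The sections in $V_0$ generate $\sE$ over $S\times(\PP^4\setminus\ell)$. Hence the part of $\sW_1$ lying over $R\setminus\ell$ is a limit of open subsets of a vector bundle over $F\times\sX\times(\PP^4\setminus\ell)$. The localization sequence gives
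\[
\xi=a|_{\sW_1}+b,\qquad a\in K_0(M\times S\times\PP^4)_\Q,
\]
where $b$ is a combination of coherent sheaves supported over $\ell$. As $\xi$ and $a$ lift to $\sW_2$, so does $b$.

Let $g:\sW_1\to M\times R$ be the projection. Its extension $\sW_2\to M\times R_2$ is a projective local complete intersection morphism between flat $k[t]/(t^2)$-schemes. The direct image along it preserves perfect complexes and commutes with reduction modulo $t$. So $g_*b$ lifts to $M\times R_2$. On the other hand $g_*b$ comes from $K_0(M_k\times\ell)_\Q$, so
\[
g_*b=u\boxtimes[\sO_\ell]+u'\boxtimes[\sO_z]
\]
with $z\in\ell(k)$ and $u,u'\in K_0(M_k)_\Q$. The second term lifts, because $z$ does. Proposition~\ref{obstr} now gives $\ch(u)=0$. If $\zeta$ is the hyperplane class of $\PP^4$, we conclude that
\[
\zeta\cdot\ch(g_*\xi)=\zeta\cdot\ch(g_*(a|_{\sW_1})).
\]

We apply Grothendieck--Riemann--Roch to both sides and push forward to $M_k$. The left side becomes $[\Gamma]$ plus terms of higher codimension. The scheme $\sW_1$ is cut out in $M\times S\times R$ by a section of a bundle defined on $M\times S\times\PP^4$. So the Todd class of $g$ is the restriction of an algebraic class $\tau$ on the latter variety, and the right side becomes
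\[
\pr_*\Big(\ch(a)\cdot\tau\cdot6\zeta^2\cdot\eta^e\cdot\prod_j(L_j+s_j)\Big).
\]
All these cycles are defined over $\CC$. Since $S\times\PP^4$ has dimension $e+4$, the terms with more than two factors $s_j$ vanish. The component in the codimension of $\Gamma$ is \eqref{key} with $c=2$.
\end{proof}

\section{Realizations and derivations}\label{der}

\noindent
Fix a finite set $\sS$ of embedded varieties such that every member of positive dimension has a smooth hyperplane section in $\sS$. A \emph{product} will mean a finite product of members of $\sS$, possibly empty. It is polarized by the sum $L$ of the hyperplane classes.

Let $\sC$ be the category whose objects are the finite disjoint unions of products. Its morphisms are the real linear combinations of algebraic correspondences in Betti cohomology, of all degrees. The degree of a correspondence is the even integer by which it shifts cohomology. This is a rigid tensor category in which every object is self-dual. Cup product, integration and the identity \eqref{key} all make sense in $\sC$.

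\begin{defn}\label{real}
A \emph{realization} is an $\R$-linear symmetric tensor functor $H$ from $\sC$ to finite-dimensional non-negatively graded real vector spaces, with the Koszul sign rule, which preserves the degrees of morphisms. It is equipped with a tensor automorphism $C$ of degree $0$ such that $C^2=(-1)^j$ on $H^j$. For every product $W$ of dimension $n$ and every $j\le n$ we require:
\begin{itemize}
\item[(i)] $L^{n-j}:H^j(W)\to H^{2n-j}(W)$ is bijective;
\item[(ii)] $(-1)^{j(j+1)/2}\int L^{n-j}x\cdot Cx>0$ for all primitive $x\ne0$ in $H^j(W)$.
\end{itemize}
A linear map $H(W)\to H(W')$ is \emph{algebraic} if it comes from $\sC$. A class in $H(W)$ is regarded as a map from $H({\rm pt})=\R$.
\end{defn}

Real Betti cohomology with its Weil operator is a realization. In any realization we have the operators $\theta_i$, the projectors $\pi_j$ onto $H^j$, and the $\mathfrak{sl}_2$-triple $L$, $\Lambda$, $h=[L,\Lambda]=\sum_j(j-n)\pi_j$. Put $w=e^Le^{-\Lambda}e^L$, and define
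\[
*=(-1)^{j(j+1)/2}\,wC\quad\text{on }H^j(W).
\]
For $x$ primitive of degree $j$ this is Weil's formula
\[
*\frac{L^ax}{a!}=(-1)^{j(j+1)/2}\frac{L^{n-j-a}Cx}{(n-j-a)!}.
\]
Hence $(x,y)=\int x\cdot*y$ is a scalar product on $H(W)$. For $X\in\sS$ of dimension $n$ and $i<n$ we put
\[
\mu_i=\theta_iL^{n-i-1}.
\]
This operator vanishes outside degree $i+2$ and satisfies $\mu_iL=\pi_i$.

\begin{defn}
A \emph{derivation} of $H$ of degree $\delta$ is a family of endomorphisms $D$ of degree $\delta$ of the spaces $H(W)$ which commutes with all algebraic maps and satisfies
\[
D(x\otimes y)=Dx\otimes y+(-1)^{\delta\deg x}\,x\otimes Dy .
\]
The space of these derivations is denoted by $\fu_\delta$.
\end{defn}

A derivation is determined by its action on the members of $\sS$. It vanishes on $H({\rm pt})$, so it is skew for the Poincar\'e pairing in the graded sense. The graded commutator maps $\fu_\delta\times\fu_{\delta'}$ to $\fu_{\delta+\delta'}$. Conjugation by $C$ acts on $\fu_\delta$ with square $(-1)^\delta$.

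\begin{prop}\label{bound}
Let $\delta>0$ and suppose that $\fu_\delta\ne0$. Choose $X\in\sS$ of least dimension with $\fu_\delta H(X)\ne0$, and then the least $i$ with $\fu_\delta H^i(X)\ne0$. Let $\fv$ be the image of $\fu_\delta$ in ${\rm Hom}(H^i(X),H^{i+\delta}(X))$. Then $\delta=1$, $i<\dim X$, and $\dim\fv$ is even and at most $2c$.
\end{prop}

\begin{proof}
Let $n=\dim X$. A derivation of positive degree which kills $H^{<n}(X)$ kills $H^{>n}(X)$, as it commutes with $L$. It kills $H^n(X)$ by duality. So $i<n$. Let $Y\in\sS$ be a hyperplane section of $X$. By the choice of $X$, the space $\fu_\delta$ kills $H(Y)$. Therefore it kills the image of every $\Gamma_J$ in \eqref{key}.

We claim that $\delta$ is odd and that $\delta\dim\fv\le2c$. This implies the proposition. Indeed conjugation by $C$ is then a complex structure on $\fv\ne0$, so that $\dim\fv$ is even and $\delta\le c\le2$. Suppose the claim is false. We will produce a non-zero differential operator with constant coefficients which kills all homogeneous polynomials of positive degree.

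\smallskip

\emph{Step 1.} Let $q=\dim H^i(X)$. Consider the $\fu_\delta$-module
\[
Q=\big(H(X)/H^{<i}(X)\big)\otimes\R^q,
\]
where $\R^q$ has trivial action and is placed in degree $-i$. Then $Q=A\oplus Q_+$ with $A$ in degree $0$ and $Q_+$ in positive degrees. A basis of $H^i(X)$ gives an element $v\in A$ such that $D\mapsto Dv$ is injective on $\fv$.

Compose \eqref{key} with $\mu_i^{\otimes r}$ on the left and with $(\iota^*)^{\otimes r}$ on the right. Since $\iota_*\iota^*=L$, we get for all $a_1,\dots,a_r\in A$
\begin{equation}\label{tensors}
a_1\otimes\dots\otimes a_r=\sum_{|J|\le c}\big(\mu_i^{\otimes J}\otimes\pi_i^{\otimes J'}\big)(\gamma_J).
\end{equation}
Here $J'$ is the complement of $J$, and $\gamma_J\in Q^{\otimes r}$ is the image of $\Gamma_J(\iota^*a_1\otimes\dots\otimes\iota^*a_r)$. It has degree $2|J|$ and is killed by $\fu_\delta$.

Write $\Sym$ for the free graded commutative algebra. Multiplying the factors indexed by $J'$, we send $\gamma_J$ to an invariant element $\bar\gamma_J$ of
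\[
Q^{\otimes J}\otimes\Sym(Q)=\Sym(A)\otimes E_J,\qquad E_J=\Sym(Q_+)\otimes Q^{\otimes J}.
\]
Let $E_J^\circ$ be the part of $E_J$ of degree $2|J|$. It is finite-dimensional and depends only on $|J|$. We regard $\bar\gamma_J\in\Sym(A)\otimes E_J^\circ$ as a vector whose entries lie in the polynomial ring $\Sym(A)$. By \eqref{tensors} the monomial $a_1\cdots a_r$ is a sum of entries of the $\bar\gamma_J$, each multiplied by a polynomial of degree at most $c$.

\smallskip

\emph{Step 2.} Let $(\alpha_s)$ be a basis of $A$. A derivation $D\in\fu_\delta$ acts on $\Sym(A)\otimes E_J$ by
\[
D(u\otimes x)=\sum_s\frac{\partial u}{\partial\alpha_s}\otimes(D\alpha_s)\,x+u\otimes Dx .
\]
Thus the invariants in $\Sym(A)\otimes E_J^\circ$ are the solutions of a linear system of differential equations with constant coefficients. The system does not depend on $r$. If in its matrix we replace $\partial/\partial\alpha_s$ by the $s$-th coordinate of $v$, we obtain the linear map
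\begin{equation}\label{symbol}
x\longmapsto\big((Dv)\,x+Dx\big)_{D},\qquad x\in E_J^\circ,
\end{equation}
where $D$ runs through a basis of $\fu_\delta$.

This map is injective. To see this, grade $E_J$ by the number of factors in $\Sym(Q_+)$. This number is preserved by $x\mapsto Dx$ and raised by multiplication with $Dv$. So the top component $x'$ of a non-zero element of the kernel satisfies $(Dv)x'=0$ for all $D$. For even $\delta$ this is impossible, since a non-zero even generator is not a zero divisor on $E_J$. For odd $\delta$ it forces $x'$ to be divisible by a product of $\dim\fv$ independent generators of degree $\delta$. Then $\delta\dim\fv\le2|J|\le2c$, which we have excluded.

\smallskip

\emph{Step 3.} By Step 2 the matrix of the system has a non-zero maximal minor in $\R[\partial/\partial\alpha_s]$. By Cramer's rule this minor kills every entry of every solution. Let $\rho\ne0$ be the product of these minors for $|J|=0,\dots,c$.

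If $\rho^ju=0$ and $\alpha\in A$, then $\rho^{j+1}(\alpha u)=0$, because the commutator of $\rho^{j+1}$ with $\alpha$ is a multiple of $\rho^j$. By Step 1 it follows that $\rho^{c+1}$ kills $a_1\cdots a_r$ for all $r\ge1$ and all $a_1,\dots,a_r\in A$. But a non-zero differential operator with constant coefficients is surjective on $\Sym(A)$. This contradiction proves the claim.
\end{proof}

The next argument is the usual deduction of the K\"ahler identities from Weil's formula, as in \cite[Sec.~3.1]{Hu}.

\begin{prop}\label{reduce}
Let $d\in\fu_1$. Then $d^2=0$, and $H'=\ker d/{\rm im}\,d$ is again a realization. Consequently there is a realization without non-zero derivations of positive degree.
\end{prop}

\begin{proof}
Put $d'=C^{-1}dC\in\fu_1$. By Proposition~\ref{bound} we have $\fu_2=0$. So $d^2=0$ and $[d,d']=0$, where brackets are graded. Algebraic maps commute with $d$, and the K\"unneth formula for complexes shows that $H'$ is a symmetric tensor functor on $\sC$.

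Let $W$ be a product. Since $d$ is skew for the Poincar\'e pairing, its adjoint for the scalar product is given on $H^j(W)$ by
\[
d^\dagger=(-1)^j*^{-1}d\,*=(-1)^{j+j^2}w^{-1}d'w=w^{-1}d'w .
\]
We have $[L,d']=0$ and $[h,d']=d'$. Thus $d'$ is a highest weight vector of weight $1$ for $\mathfrak{sl}_2$, and therefore
\[
d^\dagger=[\Lambda,d'],\qquad[L,d^\dagger]=d'.
\]
For $\Box=[d,d^\dagger]$ this gives $[L,\Box]=[d,d']=0$. Since $C^{-1}d'C=-d$, we also have $C^{-1}\Box\,C=-[d',[\Lambda,d]]$. Applying ${\rm ad}\,\Lambda$ to $[d,d']=0$ shows that this equals $\Box$.

So the orthogonal projection onto $\ker\Box\cong H'(W)$ commutes with $L$, $h$ and $C$. We define $C$ on $H'(W)$ through this isomorphism. Conditions (i) and (ii) of Definition~\ref{real} are then inherited from $H(W)$. If $z$ and $Cz$ are both $d$-closed, then $C[z]=[Cz]$. This applies to $z=\varphi(x)$ and to $z=x\otimes y$ for harmonic $x,y$ and algebraic $\varphi$. Hence $C$ is a tensor automorphism of $H'$.

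For the last assertion take a realization for which $\sum_{X\in\sS}\dim H(X)$ is minimal. Then $\fu_1=0$ by what we have shown, and $\fu_\delta=0$ for $\delta>1$ by Proposition~\ref{bound}.
\end{proof}

\section{Fractions of algebraic classes}\label{frac}

\noindent
Let $H$ be a realization. Call a subspace of $H(W)$ \emph{algebraic} if it is the image of an algebraic map. We begin with a version of Cramer's rule which does not require separating even from odd degrees.

\begin{lem}\label{kernel}
The kernel of an algebraic map $\varphi:E\to E'$ is an algebraic subspace.
\end{lem}

\begin{proof}
Let $r\ge1$ be minimal such that the group algebra $\R[\mathfrak S_r]$ does not act faithfully on $({\rm im}\,\varphi)^{\otimes r}$. It exists because $r!$ grows faster than any exponential. Choose $\epsilon$ in the annihilator, with non-zero coefficient at the identity. Let $\epsilon_0$ be its part supported on $\mathfrak S_{r-1}$. By minimality $\varphi^{\otimes(r-1)}\epsilon_0\ne0$.

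The algebraic map $\psi=(\varphi^{\otimes(r-1)}\otimes1)\,\epsilon$ satisfies $(1\otimes\varphi)\psi=0$. So it takes values in $E'^{\otimes(r-1)}\otimes\ker\varphi$. For $x\in\ker\varphi$ we have
\[
\psi(y\otimes x)=\varphi^{\otimes(r-1)}(\epsilon_0y)\otimes x .
\]
Contracting $\psi$ with the Poincar\'e pairing of $E'^{\otimes(r-1)}$ therefore gives an algebraic map $E'^{\otimes(r-1)}\otimes E^{\otimes r}\to E$ with image $\ker\varphi$.
\end{proof}

\begin{prop}\label{fraction}
Suppose that $H$ has no non-zero derivation of positive degree. Then for every $X\in\sS$ and every $i$ there is a non-zero algebraic class $\nu$ such that $\nu\otimes\theta_i$ is algebraic.
\end{prop}

\begin{proof}
Algebraic subspaces are stable under sums, tensor products and images by algebraic maps. By Lemma~\ref{kernel} they are also stable under intersections, preimages by algebraic maps and annihilators for the Poincar\'e pairing.

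Define a category $\sT$ as follows. An object is a quotient $E/E'$, where $E'\subset E$ are algebraic subspaces of some $H(W)$. A morphism $E/E'\to E_1/E_1'$ is a linear map whose graph has algebraic preimage in $E\oplus E_1$. By the stability properties just listed, $\sT$ is closed under composition, sums, kernels, cokernels, inverses of bijective morphisms, tensor products and duals. So $\sT$ is a rigid abelian tensor category with ${\rm End}(1)=\R$, and it contains all algebraic maps. The forgetful functor $\omega$ to super vector spaces is an exact faithful tensor functor.

We use super Tannaka duality \cite[8.19]{De2} in the following form. An even linear map between objects of $\sT$ is a morphism of $\sT$ if it commutes with every tensor automorphism $g$ of $\omega$ over every supercommutative $\R$-algebra $B$. We claim that every such $g$ preserves the grading of the spaces $H(W)\otimes B$.

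Write $g=\sum_\delta g_\delta$, where $g_\delta$ raises the degree on $H$ by $\delta$. Each $g_\delta$ commutes with algebraic maps, because these are sums of homogeneous algebraic maps. First let $\delta<0$. We show that $g_\delta$ vanishes on every $X\in\sS$ by induction on $n=\dim X$, the case $n=0$ being clear. If $Y\in\sS$ is a hyperplane section, then $\iota^*g_\delta=0$ and $g_\delta\iota_*=0$. By hard Lefschetz $\iota^*$ is injective in degrees $<n$, and the image of $\iota_*$ contains all degrees $>n$. Hence $g_\delta=0$ on $H(X)$, and so on all objects.

It follows that $g_0$ is a tensor automorphism of $H\otimes B$, and so is $u=g_0^{-1}g$. Suppose $u\ne1$, and let $\delta>0$ be minimal with $u_\delta\ne0$. Then $u_\delta$ satisfies the Leibniz rule. A suitable linear form on $B$ turns it into a non-zero element of $\fu_\delta$, against our hypothesis. This proves the claim.

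As $g$ preserves degrees and commutes with $L$, it commutes with $\theta_i$. So $\theta_i$, viewed as a map $\R\to H(X\times X)$, is a morphism of $\sT$. Its graph $\R\cdot(1,\theta_i)$ is the image of an algebraic map $H(W)\to\R\oplus H(X\times X)$. The two components of this map are dual to algebraic classes of the form $\nu\ne0$ and $\nu\otimes\theta_i$.
\end{proof}

\section{Inverse Lefschetz operators}\label{inv}

\noindent
We now use \eqref{key} a second time, in order to find one denominator which serves for all tensor powers of the $\theta_i$.

\begin{thm}\label{alg}
Suppose that the realization $H$ has no non-zero derivation of positive degree. Then $\theta_i$ is algebraic on $H(X)$ for all $X\in\sS$ and all $i$.
\end{thm}

\begin{proof}
Let $\Sigma$ be a set of even linear maps between spaces $H(W)$. Let $\langle\Sigma\rangle$ be the collection of maps generated by $\Sigma$ and the algebraic maps under linear combinations, composition and tensor products. By duality it is stable under transposition, and we may view its members as classes. Call $\Sigma$ \emph{bounded} if there is a non-zero algebraic class $\nu$ such that $\nu\otimes\varphi$ is algebraic for all $\varphi\in\langle\Sigma\rangle$. The empty set is bounded.

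Suppose that $\Sigma$ is bounded by $\nu$. Let $\lambda$ be an even map, and suppose there is a non-zero algebraic class $\nu'$ with
\begin{equation}\label{crit}
\nu'\otimes\lambda^{\otimes r}\in\langle\Sigma\rangle\quad\text{for all }r\ge0.
\end{equation}
Then $\Sigma\cup\{\lambda\}$ is bounded by $\nu\otimes\nu'$. Indeed, every member of $\langle\Sigma\cup\{\lambda\}\rangle$, viewed as a class, is a finite sum $\sum_r\varphi_r(\lambda^{\otimes r})$ with $\varphi_r\in\langle\Sigma\rangle$.

We construct a bounded set $\Sigma$ such that $\langle\Sigma\rangle$ contains the $\theta_i$ of all members of $\sS$, treating these in order of increasing dimension. In dimension $0$ there is nothing to do. Let $X\in\sS$ have dimension $n>0$ and let $Y\in\sS$ be a hyperplane section. Then $\langle\Sigma\rangle$ already contains the operators $\theta_i^Y$ and $\pi_i^Y=\theta_i^YL^{n-1-i}$ of $Y$ for $i<n$. Put
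\[
\lambda_i=\mu_i\,\iota_*:H(Y)\to H(X),\qquad0\le i<n .
\]
We have $\lambda_i=\lambda_i\pi_i^Y$ and $\lambda_i\iota^*=\pi_i$. We adjoin $\lambda_0,\lambda_1,\dots$ to $\Sigma$ one after the other. Once $\lambda_0,\dots,\lambda_{i-1}$ have been adjoined, $\langle\Sigma\rangle$ contains $\pi_{\ge i}=1-\sum_{j<i}\pi_j$. From \eqref{key} we get
\[
\lambda_i^{\otimes r}=\sum_{|J|\le c}\big(\mu_i^{\otimes J}\otimes\pi_i^{\otimes J'}\big)\circ\Gamma_J\circ(\pi_i^Y)^{\otimes r}.
\]
The image of $\Gamma_J\circ(\pi_i^Y)^{\otimes r}$ has total degree $ri+2|J|$, and $\mu_i$ vanishes outside degree $i+2$. In any component on which $\mu_i^{\otimes J}$ is non-zero, the degrees of the factors indexed by $J'$ therefore add up to $i|J'|$. If they are all at least $i$, they are all equal to $i$. Consequently
\begin{equation}\label{power}
\lambda_i^{\otimes r}=\sum_{|J|\le c}\big(\mu_i^{\otimes J}\otimes\pi_{\ge i}^{\otimes J'}\big)\circ\Gamma_J\circ(\pi_i^Y)^{\otimes r}.
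\end{equation}
In each summand everything belongs to $\langle\Sigma\rangle$ except for at most $c$ factors $\mu_i$. By Proposition~\ref{fraction} there is a non-zero algebraic class $\nu_0$ such that $\nu_0\otimes\mu_i$ is algebraic. Thus \eqref{crit} holds for $\lambda_i$ with $\nu'=\nu_0^{\otimes c}$, and $\lambda_i$ can be adjoined.

For $i<n$ we have $\lambda_i=\theta_i\iota_*L^{n-1-i}$, with transpose ${}^t\lambda_i=L^{n-1-i}\iota^*\theta_i$. Hence
\[
\lambda_i\circ\theta_i^Y\circ{}^t\lambda_i=\theta_i\,\iota_*L^{n-1-i}\iota^*\,\theta_i=\theta_iL^{n-i}\theta_i=\theta_i .
\]
So $\langle\Sigma\rangle$ now contains $\theta_i$, $\pi_i$ and $\pi_{2n-i}$ for $i<n$, and therefore also $\theta_n=\pi_n$. This completes the construction of $\Sigma$.

It remains to cancel the class $\nu\in H(W)$ which bounds $\Sigma$. After projecting to a summand we may assume that $W$ is a product. For a member of $\sS$ the operators $\Lambda$ and $\pi_j$ are non-commutative polynomials in $L$ and the $\theta_i$, see \cite[1.4]{Kl}. On $W$ the operator $\Lambda$ is the sum of those of the factors. So $w$ and the $\pi_j$ of $W$ lie in $\langle\Sigma\rangle$. As $\nu$ is algebraic, $C\nu=\nu$, and thus $*\nu\in\langle\Sigma\rangle$. Therefore $\nu\otimes*\nu\otimes\theta_i$ is algebraic. Contracting the first two factors shows that $(\nu,\nu)\,\theta_i$ is algebraic, and $(\nu,\nu)>0$.
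\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\sS$ containing $X$. By Proposition~\ref{reduce} and Theorem~\ref{alg} there is a realization $H$ in which all $\theta_i$ are algebraic. Then $\Lambda$, $w$ and the $\pi_j$ are algebraic on every product $W$, and $*$ preserves algebraic classes. So the intersection pairing is non-degenerate on the algebraic classes in $H(W)$. Intersection numbers are endomorphisms of the unit object of $\sC$, so they are the same in every realization. Hence the space of algebraic classes in $H(W)$ is $\Num^*(W)_\R$. Now (i) follows from the algebraicity of $\theta_{2p}$, and (ii) follows from Definition~\ref{real}(ii).

We also obtain $\pi_j$ and $\theta_i$ in $\Num^*(X\times X)_\R$. We have to show that they are rational and canonical. The element $h=\sum_j(j-n)\pi_j$ satisfies
\[
h\text{ is central in }\Num^n(X\times X)_\R,\qquad[h,L]=2L,\qquad h\in[L,\Num^{n-1}(X\times X)_\R].
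\]
This is a system of linear conditions defined over $\Q$. The difference $z$ of two solutions commutes with $L$ and is a commutator $[L,y]$. Then $z^a=[L,yz^{a-1}]$ has trace zero in the regular representation for all $a\ge1$, so $z$ is nilpotent. The algebra $\Num^n(X\times X)_\R$ is semisimple by \cite[Thm.~1]{Ja}, and $z$ is central in it. So $z=0$.

Thus $h$ is rational and does not depend on $\sS$ or $H$. The same holds for the $\pi_j$, which are polynomials in $h$. It also holds for $\theta_i$, which is the unique solution of $\theta_iL^{n-i}=\pi_i$ and $\theta_i\pi_{2n-i}=\theta_i$. Each of the other assertions in (iii) concerns finitely many polarized varieties, and follows by putting all of them into $\sS$.

The $\pi_j$ therefore define a tensor grading on the category of numerical motives, which is semisimple abelian by \cite{Ja}. Change the commutativity constraint by the sign $(-1)^{jj'}$ on a product of objects of degrees $j$ and $j'$. The dimension of a motive then equals the dimension of the corresponding subspace in a realization as above. So it is a non-negative integer, and the category is Tannakian by \cite[Thm.~7.1]{De2}.
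\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $\sS$ be a chain $X=X_n\supset X_{n-1}\supset\dots\supset X_0$ of smooth hyperplane sections, and let $H$ be real Betti cohomology. A rational class which is a real combination of algebraic classes is a rational combination of them. So if $\Lef_X$ fails, Theorem~\ref{alg} and Proposition~\ref{bound} show that $\fu_1\ne0$.

The space $\fu_1$ consists of those elements of degree $1$ in $\bigoplus_j{\rm End}\,H(X_j)$ whose extension by the Leibniz rule kills the algebraic classes on all products. These are rational Hodge classes, so $\fu_1$ is the real span of a rational sub-Hodge structure. By Proposition~\ref{bound} there are $i<j$ such that the image $\fv$ of $\fu_1$ in ${\rm Hom}(H^i(X_j),H^{i+1}(X_j))$ is non-zero, of even dimension at most $2c$.

By the Lefschetz hyperplane theorem $H^i(X)\to H^i(X_j)$ is bijective and $H^{i+1}(X)\to H^{i+1}(X_j)$ is injective. Hence the image of $\fu_1$ in ${\rm Hom}(H^i(X),H^{i+1}(X))$ is isomorphic to $\fv$. This proves (ii). A rational element of $\fu_1$ with non-zero image in $\fv$ gives (i).
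\end{proof}

\begin{thebibliography}{BBD}

\bibitem[An]{An} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem[Be]{Be} A.~Beilinson, \emph{Remarks on Grothendieck's standard conjectures}, arXiv:1006.1116.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BEK]{BEK} S.~Bloch, H.~Esnault, M.~Kerz, \emph{Deformation of algebraic cycle classes in characteristic zero}, arXiv:1310.1773.

\bibitem[De1]{De1} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[De2]{De2} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Progr. Math. \textbf{87}, Birkh\"auser (1990), 111--195.

\bibitem[DS]{DS} M.~Duflo, V.~Serganova, \emph{On associated variety for Lie superalgebras}, arXiv:math/0507198.

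\bibitem[GG]{GG} M.~Green, P.~Griffiths, \emph{Formal deformation of Chow groups}, The legacy of Niels Henrik Abel, Springer (2004), 467--509.

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.

\bibitem[Hu]{Hu} D.~Huybrechts, \emph{Complex geometry. An introduction}, Springer (2005).

\bibitem[Ja]{Ja} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992), 447--452.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland (1968), 359--386.

\bibitem[Mor]{Mor} M.~Morrow, \emph{A case of the deformational Hodge conjecture via a pro Hochschild--Kostant--Rosenberg theorem}, arXiv:1310.1900.

\bibitem[OS]{OS} P.~O'Sullivan, \emph{Super Tannakian hulls}, arXiv:2012.15703.

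\bibitem[Vo]{Vo} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.

\end{thebibliography}

\end{document}
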